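# A local limit theorem for the independence number of a sparse random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the independence number of the Erdős–Rényi graph $G(n,p)$ whenever $np\to\infty$ and $p\le n^{-1/2}$. For $p\ll(\log n/n)^{2/3}$, its variance is asymptotic to $8\log^2(np)/(n^2p^3)$ and it satisfies a central and a local limit theorem. For $p$ of order $(\log n/n)^{2/3}$, it is asymptotically the integer part of a normal variable. It is concentrated on two values exactly when $p\gg(\log n/n)^{2/3}$. This answers a question of Bohman and Hofstad. The proof applies the Efron–Stein inequality to the logarithm of the number of clusters of large independent sets.

## 1. Introduction

How likely is the optimum of a random combinatorial problem to take one given value? For counting statistics, a good deal is known about the corresponding question. Röllin and Ross [19] obtained local limit theorems for isolated vertices and triangles in $G(n,p)$ by combining a normal approximation with a bound on the smoothness of the distribution. Subgraph counts have since been treated by Gilmer and Kopparty [15], Sah and Sawhney [20], Araújo and Mattos [2], and Cohen Antonir, Hoshen and Zhukovskii [9].

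Röllin and Ross also handled one optimum, the independence number of a geometric random graph with small connection radius. There a normal approximation was already available, and smoothness came from an embedded sum of independent variables carrying a fixed share of the variance. For the independence number $W$ of $G(n,p)$ with $np\to\infty$, neither ingredient is at hand. Small components carry a vanishing share of the variance, and in much of the sparse range even the order of the fluctuations was unknown.

Put
$$
\sigma^2=\frac{8\log^2(np)}{n^2p^3}.
$$
Our main result, Theorem 2.5, contains the following statement. If $1/n\ll p\ll(\log n/n)^{2/3}$, then $\operatorname{Var}W\sim\sigma^2$ and
$$
\sup_{k\in\mathbb Z}\left|\mathbb P(W=k)-\frac1{\sqrt{2\pi}\,\sigma}\exp\left(-\frac{(k-\mathbb EW)^2}{2\sigma^2}\right)\right|=o(\sigma^{-1}).\tag{1.1}
$$
The average degree may grow arbitrarily slowly. The upper restriction on $p$ only says that $\sigma\to\infty$, and the theorem also describes $W$ when $\sigma$ is bounded.

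For constant $p$, Matula [18] and Bollobás and Erdős [6] showed that $W$ is concentrated on two values. Frieze [13] located $W$ to within $o(1/p)$ in the sparse case. The closest work to ours is that of Bohman and Hofstad [4], who extended two-point concentration to $p>n^{-2/3+\varepsilon}$. They recorded an argument of Sah and Sawhney showing that it fails in general for $p\ll(\log n/n)^{2/3}$, and they asked for the extent of concentration when $1/n\ll p\le n^{-2/3}$.

In [5] they proved two-point concentration in $G(n,m)$ for $m>n^{5/4+\varepsilon}$. It follows that the number of edges governs $W$ when $p>n^{-3/4+\varepsilon}$. For smaller $p$, the standard upper bound on the fluctuations is $O(\sqrt{\mathbb EW})$, from Talagrand's inequality; see Janson, Łuczak and Ruciński [17]. This exceeds $\sigma$ by a factor of order $np/\sqrt{\log(np)}$.

### Counting clusters

The following informal description may help in reading the proof. Add edges one at a time. The independence number falls by one about every $D=(np)^2/(4\log(np))$ steps. After $t\approx n^2p/2$ steps the Efron–Stein inequality therefore bounds the variance by about $t/D$, whereas $\sigma^2\approx t/D^2$. The loss occurs because $W$ moves in rare jumps.

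We replace $W$ by a quantity that moves steadily. Nearly maximum independent sets fall into well separated clusters. Let $N_k$ count the clusters that contain a set of size $k$. We show that, while $N_k$ is large, almost every new edge destroys almost the same proportion of these clusters. The Efron–Stein inequality then shows that $\log N_k$ is nearly determined by the number of edges. So is the time at which $N_k$ reaches zero. We never compute where this happens, and we do not need a second moment estimate for the total number of clusters.

Several ingredients come from earlier work. The separation of independent sets into clusters was studied by Coja-Oghlan and Efthymiou [10] and Gamarnik and Sudan [14]. Ding, Sly and Sun [11] counted clusters, by the second moment method, to show that the independence number of a random regular graph of large fixed degree has bounded fluctuations. Comparing systems that differ by one vertex is the cavity method; see Aizenman, Sims and Starr [1]. The link between small overlaps and small variance is a theme of Chatterjee [8]. Exposing edges in stages was used to prove local limit theorems by Behrisch, Coja-Oghlan and Kang [3].

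Section 2 states the main theorem and derives it from three lemmas. Section 3 develops the estimates for clusters, and Section 4 applies them to prove the three lemmas.

## 2. Main result

Write $\alpha(G)$ for the independence number of $G$. Throughout, $d=np\to\infty$ and $p\le n^{-1/2}$. Limits are taken as $n\to\infty$, and inequalities are asserted for large $n$. We write "whp" for "with probability tending to one", and $C$ for constants that may change from line to line. Let
$$
L=\log d,\qquad \rho=\frac{2L}{d},\qquad \theta=e^{-2}\rho^2,\qquad
\kappa=\frac{\log(1/\theta)}{p}=\frac2p\,(L-\log L+1-\log2).
$$
Note that $\kappa\sim\rho n$. We need only one earlier result about $W$.

**Theorem 2.1 (Frieze [13]).** *If $np\to\infty$ and $p\to0$, then $p(W-\kappa)\to0$ in probability.*

Let $e_1,e_2,\dots$ be independent uniform pairs of distinct vertices of $[n]$. Let $G_m$ have edge set $\{e_1,\dots,e_m\}$. Evaluating this process at an independent $\mathrm{Po}(s)$ time gives $G(n,p_s)$, where $p_s=1-\exp(-s/\binom n2)$. Define $t$ by $p_t=p$, and take $W=\alpha(G_M)$ with $M\sim\mathrm{Po}(t)$ independent of the process. With $D=L/\rho^2$ and $B=\sqrt t+D$, we have
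$$
t\sim nd/2,\qquad \sigma\sim\sqrt t/D,\qquad B\sim(1+\sigma)D.\tag{2.1}
$$

For fixed real $c$, replacing $t$ by $t(1+c/L)$ changes $\kappa$ by $-(2c+o(1))/p$. Also $\sqrt t=o(t/L)$, and $\alpha(G_m)$ is non-increasing in $m$. Hence, for fixed $\eta>0$ and $m_\pm=\lfloor t(1\pm\eta/L)\rfloor$, Theorem 2.1 shows that whp
$$
\alpha(G_{m_-})\ge\kappa+\frac\eta p,\qquad
\alpha(G_{m_+})\le\kappa-\frac\eta p,\qquad
|W-\kappa|\le\frac{\eta}{4p}.\tag{2.2}
$$
From now on, let $\eta\to0$ so slowly that $\eta\ge L^{-1/2}$ and (2.2) still holds whp. Then
$$
\sigma p/\eta=O\big(L^{3/2}(nd)^{-1/2}\big),\qquad 1+\sigma=o(\eta/p),\qquad B=o(\eta t/L).\tag{2.3}
$$
Put $k_0=\lfloor\kappa-2\eta/p\rfloor$. Let $k_*$ be an integer median of $W$, so that $|k_*-\kappa|\le\eta/(4p)$.

Let $T_k$ be the first $m\in[m_-,m_+]$ with $\alpha(G_m)<k$, or $m_+$ if there is none. Put $S_k=T_k-T_{k+1}$. For $m_-\le m<m_+$,
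$$
\alpha(G_m)=k\quad\Longleftrightarrow\quad T_{k+1}\le m<T_k.\tag{2.4}
$$
The next three lemmas are proved in Section 4.

**Lemma 2.2.** *For $0<x\le\eta/p$, we have $\mathbb P(|W-k_*|>x)\le C(1+\sigma)^4x^{-4}$.*

**Lemma 2.3.** *Uniformly in $k>k_0$, we have $\mathbb E(S_k-D)_+=o(D)$. Uniformly in $|k-\kappa|\le\eta/(2p)$, we have $\mathbb E|S_k-D|=o(D)$.*

**Lemma 2.4.** *If $m_*$ is a median of $T_{k_*}$, then $T_{k_*}=m_*+o_P(B)$.*

Let $\xi$ be the number of edges of $G(n,p)$, standardized to have mean zero and variance one. Let $\zeta$ be standard normal, with density $\varphi$.

**Theorem 2.5.** *Let $np\to\infty$ and $p\le n^{-1/2}$. There are real numbers $\mu=\mu_n$ with the following properties.*

(i) *$W=\lfloor\mu-\sigma\xi+o_P(1+\sigma)\rfloor$.*

(ii) *If $\sigma$ is bounded away from zero, then*
$$
\sup_{k\in\mathbb Z}\big|\mathbb P(W=k)-\mathbb P(\lfloor\mu+\sigma\zeta\rfloor=k)\big|=o(\sigma^{-1}),
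$$
*and the total variation distance between the laws of $W$ and $\lfloor\mu+\sigma\zeta\rfloor$ tends to zero.*

(iii) *If $\sigma\to\infty$, then $\mathbb EW=\mu+o(\sigma)$, $\operatorname{Var}W\sim\sigma^2$, and (1.1) holds.*

*Proof.* Put $\mu=k_*+(m_*-t)/D$. For fixed $A$, Lemmas 2.3 and 2.4 give
$$
\max_{|k-k_*|\le A(1+\sigma)}|T_k-t-(\mu-k)D|
\le|T_{k_*}-m_*|+\sum_{|j-k_*|\le A(1+\sigma)}|S_j-D|=o_P(B).\tag{2.5}
$$
By Chebyshev's inequality, $M\in[m_-,m_+)$ except with probability $O(L^3/t)=o(1/n)$. Since $k_*$ is a median, each of the events $M<T_{k_*}$ and $M\ge T_{k_*+1}$ has probability at least $1/2-o(1)$. Therefore $m_*=t+O(B)$ and $\mu=k_*+O(1+\sigma)$.

(i) By Lemma 2.2, $W=k_*+O_P(1+\sigma)$. We can thus insert (2.5) into $T_{W+1}\le M<T_W$. This shows that $\mu-(M-t)/D$ lies within $o_P(1+\sigma)$ of the interval $[W,W+1)$. The difference between $M$ and the number of edges is a sum of independent variables, one for each pair, with total variance $O(n^2p^2)=o(t)$. Hence $(M-t)/D=\sigma\xi+o_P(\sigma)$, and (i) follows.

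(ii) Here $B=O(\sqrt t)$. Also, by Lemma 2.2 and (2.3),
$$
\mathbb P(|W-k_*|>\eta/p)=o(n^{-2}).\tag{2.6}
$$
Since $\sigma\le\sqrt n$, this deals with $k\le k_0$. The Poisson probabilities $b(m)=\mathbb P(M=m)$ satisfy $\sqrt t\,b(m)=\varphi((m-t)/\sqrt t)+o(1)$ uniformly in $m$. By (2.4),
$$
\sigma\,\mathbb P(W=k)=\mathbb EV_k+o(1),\qquad V_k=\sigma\sum_{T_{k+1}\le m<T_k}b(m).
$$
We have $V_k\le CS_k/D$. By Lemma 2.3, events of probability $o(1)$ therefore contribute $o(1)$ to $\mathbb EV_k$, uniformly in $k>k_0$.

Fix $A>1$. If $|k-\mu|\le A\sigma+1$, then (2.5) and $S_k=(1+o_P(1))D$ give
$$
V_k=\int_0^1\varphi\Big(\frac{k+x-\mu}{\sigma}\Big)\,dx+o_P(1).
$$
The integral equals $\sigma\,\mathbb P(\lfloor\mu+\sigma\zeta\rfloor=k)$, as required. For the other $k>k_0$, use (2.5) and the monotonicity of $T_k$ in $k$. Whp every $m$ in the sum defining $V_k$ has $|m-t|\ge(A-1)\sqrt t$, so $\mathbb EV_k\le\varphi(A-1)+o(1)$. Letting $A\to\infty$ proves the uniform estimate. Summing it over $|k-\mu|\le A\sigma+1$ and again letting $A\to\infty$ proves convergence in total variation.

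(iii) Lemma 2.2, (2.6) and $|W-k_*|\le n$ show that $(W-\mu)^2/\sigma^2$ is uniformly integrable. By (ii), $(W-\mu)/\sigma$ converges in law to $\zeta$. Its first two moments therefore converge, and (1.1) follows from (ii). ∎

**Corollary 2.6.** *Under the same assumptions, $W$ lies whp in a deterministic set of two values if and only if $p\gg(\log n/n)^{2/3}$.*

*Proof.* The condition is equivalent to $\sigma\to0$. If it holds, apply (i). Otherwise apply (ii) along a subsequence on which $\sigma$ is bounded away from zero. ∎

**Remarks.**

1. For $p>n^{-1/2}$, two-point concentration is contained in [4]. Together the results give the extent of concentration of $W$ whenever $np\to\infty$.
2. We do not obtain rates of convergence, and we do not treat bounded $np$. The only explicit information we give about the centre is $\mu=\kappa+o(1/p)$.

## 3. Estimating the number of clusters

Put $g=\lceil\sqrt\eta/p\rceil$. We will use
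$$
g\ge L^{-1/4}\sqrt n,\qquad pg\to0,\qquad \log(k_0/g)=O(\log L),\qquad \eta k_0=o(gL).\tag{3.1}
$$
Throughout this section $q=p_s$ for some $s$ with $|s-t|\le2\eta t/L$. All estimates are uniform in $s$ and in the level $k$. Since $q=p(1+O(\eta/L))$,
$$
(1-q)^j\sim\theta\qquad\text{for }j=k_0+O(g).\tag{3.2}
$$

Call an independent set *large* if it has at least $k_0$ vertices. A graph on a subset of $[n]$ is *clustered* if it has the following two properties.

**(C1)** Any two large independent sets share at most $g$ or at least $k_0-g$ vertices.

**(C2)** If $I$ is a large independent set and $A\subset I$ has $|A|\ge k_0-6g$, then fewer than $g$ vertices outside $I$ have no neighbour in $A$.

Both properties survive the deletion of vertices and the addition of edges. Taking $A=I$ of size $k_0$ in (C2) shows that a clustered graph has independence number less than $k_0+g$.

**Lemma 3.1.** *The graph $G(n,q)$ is clustered with probability at least $1-e^{-\sqrt n}$.*

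*Proof.* Write $k=k_0$ and $z=(en/k)(1-q)^{(k-1)/2}$. We have
$$
\log(en/k)=p\kappa/2+O(\log L/L),\qquad q(k-1)=p\kappa+O(\eta).
$$
Thus $z\le e^{C\eta}$, and the expected number of independent $k$-sets is at most $z^k\le e^{o(gL)}$.

If (C1) fails, then two independent $k$-sets share $\ell$ vertices for some $g<\ell<k-g$. Put $\ell'=k-\ell$ and $j=\min(\ell,\ell')$. The expected number of such pairs is at most
$$
\binom nk\binom k\ell\binom n{\ell'}(1-q)^{\binom k2+\ell'(k-1+\ell)/2}
\le z^{k+\ell'}\binom kj^2e^{-q\ell\ell'/2}.
$$
Here we used $\binom n{\ell'}\le(en/k)^{\ell'}(k/\ell')^{\ell'}\le(en/k)^{\ell'}\binom kj$. Now $\log\binom kj=O(j\log L)$ and $q\ell\ell'/2\ge(1/2-o(1))jL$. The bound is therefore at most $e^{-gL/3}$.

If (C2) fails, it fails with $|I|=k$ and $|A|=k-6g$. By (3.2), the probability of this is at most
$$
z^k\binom k{6g}\binom ng(1-q)^{g(k-6g)}\le\exp\big(gL-2gL+o(gL)\big).
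$$
Summing these bounds and using (3.1) completes the proof. ∎

In a clustered graph, call two large independent sets $I,J$ equivalent if $|I\cap J|>g$. In that case $|J\setminus I|\le2g$, which shows that the relation is transitive. Its classes are the *clusters*. The *height* of a cluster is the largest size of a member. For $k\ge k_0$, let $N_k(G)$ be the number of clusters of height at least $k$. If $G$ is not clustered, set $N_k(G)=0$.

Suppose $G'$ is obtained from a clustered graph $G$ by deleting vertices or adding edges. The *trace* of a cluster of $G$ consists of its members that are still independent sets of $G'$. The clusters of $G'$ are exactly the nonempty traces.

Consider a cluster of height greater than $k_0$. Deleting one vertex or adding one edge lowers its height by at most one. The height falls exactly when the vertex, or both ends of the edge, belong to every member of maximum size. In particular, for $k\ge k_0$,
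$$
\sum_v\big(N_k(G)-N_k(G-v)\big)\le(k_0+g)N_k(G).\tag{3.3}
$$

Our next lemma says that most vertices of a maximum member cannot be exchanged for others. Its proof adapts the exchange argument of Hajnal [16].

**Lemma 3.2.** *For each cluster of height $a$ in a clustered graph, there is a set $\Psi$ with $|\Psi|\ge a-2g$ such that every member $J$ with $|J|\ge a-1$ satisfies*
$$
|\Psi\setminus J|\le a-|J|.
$$

*Proof.* Fix a member $I$ of size $a$. Starting with $A=U=I$, we maintain sets $A\subset I\subset U$ such that no edge joins $A$ to $U$ and
$$
|I\setminus A|\le2|U\setminus I|<2g.
$$
For any member $J$, the set $A\cup(J\cap U)$ is independent and shares more than $g$ vertices with $I$. It therefore has at most $a$ vertices, which gives
$$
|A\setminus J|\le a-|J|+|J\setminus U|.\tag{3.4}
$$

If some member $J$ with $|J|\ge a-1$ is not contained in $U$, put $A'=A\cap J$ and $U'=U\cup J$. No edge joins $A'$ to $U'$. By (3.4), $|A\setminus J|\le2|J\setminus U|$, so $|I\setminus A'|\le2|U'\setminus I|$. Since $|J\setminus I|\le2g$, we have $|U'\setminus I|\le3g$ and hence $|A'|\ge k_0-6g$. Now (C2) gives $|U'\setminus I|<g$. We may therefore replace $(A,U)$ by $(A',U')$.

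The procedure ends with every such $J$ contained in $U$. By (3.4), $\Psi=A$ then has the required properties. ∎

For each cluster of each clustered graph, fix one such set and call it the *core*. It lies in every member of maximum size. Cores of different clusters thus share at most $g$ vertices.

We record a simple computation. Take $h$ sets of sizes $k_0+O(g)$ with pairwise intersections of size at most $g$. Join a new vertex to each old vertex independently with probability $q$, and let $U$ count the sets in which it has no neighbour. By (3.2) and $qg\to0$,
$$
\mathbb EU\sim\theta h,\qquad \mathbb EU^2\le\mathbb EU+(1+o(1))(\mathbb EU)^2.\tag{3.5}
$$
From here on, $K=d^3$.

**Lemma 3.3.** *Let $G=G(n,q)$, $\alpha=\alpha(G)$ and $k\ge k_0$. For integers $j\ge0$ and reals $x\ge1$:*

(i) $\displaystyle\mathbb E\frac{N_{k+j}}{K+N_k}\le\rho^j$;

(ii) $\mathbb P(\alpha=k+1,\ 1\le N_k\le x)\le\rho x\,\mathbb P(k\le\alpha\le k+2)$;

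(iii) $\mathbb P(\alpha=k,\ N_k>d)\le CL^{-1}\,\mathbb P(\alpha=k+1)$.

*Proof.* Let $v$ lie in the core of a cluster of height $a>k_0$. The trace of this cluster in $G-v$ has height $a-1$. If $I$ is a member of size $a$, then $I\setminus\{v\}$ contains the core of the trace. Thus $v$ has no neighbour in that core.

(i) For $j\ge1$, let $U_v$ count the clusters of $G-v$ of height at least $k+j-1$ whose core contains no neighbour of $v$. Set $U_v=0$ if $G-v$ is not clustered. The preceding observation gives
$$
\frac{N_{k+j}(G)}{K+N_k(G)}\le\frac1{k_0-2g}\sum_v\frac{U_v}{K+N_k(G-v)}.
$$
Condition on $G-v$ and use (3.5). Since $n\theta/(k_0-2g)\sim e^{-2}\rho$, we obtain
$$
\mathbb E\frac{N_{k+j}(G)}{K+N_k(G)}\le\rho\,\mathbb E\frac{N_{k+j-1}(G-v)}{K+N_k(G-v)}.
$$
The same inequality holds with fewer than $n$ vertices, so it can be iterated.

(ii) On the event in question, take a cluster of height $k+1$. For each $v$ in its core, $G-v$ is clustered, has independence number $k$ or $k+1$, and has at most $x$ clusters of height at least $k$. Moreover, $v$ has no neighbour in the core of one of these clusters. For a fixed $v$, all this has probability at most
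$$
(1+o(1))\,\theta x\,\mathbb P(k\le\alpha\le k+2).
$$
Sum over $v$ and divide by $k_0-2g$.

(iii) We may assume $k<k_0+g$. Let $\mathcal E_v$ be the event that $\alpha(G-v)=k$ and $N_k(G-v)\ge d/2$. If $\alpha=k$ and $N_k>d$, then (3.3) shows that $\mathcal E_v$ holds for at least half of the vertices. The left side of (iii) is thus at most $2\mathbb P(\mathcal E_v)$.

Condition on a graph $G-v$ satisfying $\mathcal E_v$, and choose independent $k$-sets from $\lceil d/2\rceil$ different clusters. Since $\theta d\to0$, (3.5) gives
$$
\mathbb P(U>0)\ge(\mathbb EU)^2/\mathbb EU^2\ge\theta d/3.
$$
If $U>0$, then $\alpha=k+1$ and $v$ belongs to every maximum independent set. By symmetry,
$$
\frac{\theta d}{3}\,\mathbb P(\mathcal E_v)\le\frac{k+1}{n}\,\mathbb P(\alpha=k+1).
$$
The claim follows from $\rho/(\theta d)=e^2/(2L)$. ∎

We also need a sharp upper bound on the ratio of consecutive cluster counts. Put
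$$
\lambda=\rho/\theta,\qquad R_k=\frac{N_{k-1}}{\lambda N_k+K}.
$$

**Lemma 3.4.** *Let $k>k_0$, and consider $G(n',q)$ with $n-2\le n'\le n$. For fixed $\delta>0$ and $j\ge1$,*
$$
\mathbb P(R_k>1+\delta)=O(d^{-j}),\qquad \mathbb E\log^j(1+R_k)=O(1).
$$

*Proof.* Write $\mathbb P_{n'}$ for the law of $G(n',q)$, and fix $\delta\in(0,1]$. We first show that, for $n-2g\le n'\le n$ and $x\ge1+\delta$,
$$
\mathbb P_{n'}(R_k>x)\le\tfrac12\,\mathbb P_{n'-1}\big(R_k>(1-\sqrt\rho)x\big).\tag{3.6}
$$
Suppose $R_k(G)>x$, so that $G$ is clustered. Let $\Delta_i(v)=N_i(G)-N_i(G-v)$. Call $v$ *light* if
$$
\Delta_k(v)\le(1+\delta/2)\rho N_k(G)\quad\text{and}\quad\Delta_{k-1}(v)\le\sqrt\rho\,N_{k-1}(G).
$$
By (3.3) and Markov's inequality, a proportion at least $\delta/4$ of the vertices are light. For a fixed vertex $v$, it follows that
$$
\mathbb P_{n'}(R_k>x)\le(4/\delta)\,\mathbb P_{n'}(R_k>x,\ v\text{ is light}).\tag{3.7}
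$$

On the event on the right, $R_k(G-v)>(1-\sqrt\rho)x>1$. Let $h$ be the number of clusters of $G-v$ of height exactly $k-1$. The inequality $R_k(G-v)>1$ implies
$$
h\ge(1-1/\lambda)N_{k-1}(G-v)\ge K/2.
$$
On the same event,
$$
\Delta_k(v)\le\frac{1+\delta/2}{1+\delta}\,\theta N_{k-1}(G)\le(1-\delta/5)\,\theta h.
$$

Given $G-v$, choose a member of size $k-1$ from each of these $h$ clusters, and define $U$ as in (3.5). If $G$ is clustered, then $\Delta_k(v)\ge U$. Since $\theta h\ge\theta K/2\to\infty$, Chebyshev's inequality shows that $U\le(1-\delta/5)\theta h$ has conditional probability $o(1)$. Together with (3.7), this proves (3.6).

Iterating (3.6) gives, for $n'\ge n-2$ and integers $0\le r\le g$,
$$
\mathbb P_{n'}\big(R_k>(1+\delta)(1-\sqrt\rho)^{-r}\big)\le2^{-r}.
$$
For the first assertion, replace $\delta$ by $\delta/2$ and take $r=\lfloor L^2\rfloor$. For the second, use this bound for all $r\le g$, together with $R_k\le2^n$ and $n^j2^{-g}\to0$. ∎

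The following theorem is the main estimate of this section. It says that a new edge changes the truncated logarithm of $N_k$ by an almost predictable amount. Define
$$
X_k(G)=\log\Big(1+\frac{N_k(G)}K\Big),\qquad c_k(G)=\rho^2\,\frac{N_k(G)}{K+N_k(G)}.
$$

**Theorem 3.5.** *Let $G=G(n,q)$, let $e$ be an independent uniform pair, and let $k\ge k_0+2$. Then $Z=X_k(G)-X_k(G+e)$ satisfies*
$$
\mathbb E\big(Z-c_k(G)\big)^2=o(\rho^4),\qquad \mathbb EZ^4=O(\rho^8).
$$

*Proof.* We always have $|Z|\le n$. By Lemma 3.1, the event that $G$ is not clustered is negligible in every estimate below. Put $Y=0$ on that event, and $Y=N_k(G)-N_k(G+e)$ otherwise. Write
$$
y=\frac{Y}{K+N_k(G)}\in[0,1),\qquad c=c_k(G)\in[0,\rho^2].
$$

*Step 1: a lower bound.* A cluster of height exactly $k$ contributes to $Y$ if its core contains $e$. Hence
$$
\mathbb E[y\mid G]\ge(1-o(1))\,\rho^2\,\frac{N_k-N_{k+1}}{K+N_k}.
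$$
By Lemma 3.3(i),
$$
\mathbb E[yc]\ge\mathbb Ec^2-o(\rho^4).\tag{3.8}
$$

*Step 2: upper bounds.* By symmetry we may fix $e=\{u,v\}$. Let $G'=G-u-v$ and $N_i'=N_i(G')$. Let $S$ be the set of vertices of $G'$ adjacent to $u$ or $v$.

A cluster counted by $Y$ has height $k$, and all its members of size $k$ contain $u$ and $v$. Its trace in $G'$ has height $k-2$ or $k-1$, and has a member of size $k-2$ disjoint from $S$. Lemma 3.2 therefore gives $Y\le Y_1+Y_2$, where

- $Y_1$ counts the clusters of $G'$ of height $k-2$ whose core misses $S$;
- $Y_2$ counts the clusters of $G'$ of height $k-1$ whose core meets $S$ in at most one vertex.

Given $G'$, each vertex belongs to $S$ independently with probability $1-(1-q)^2$. Any fixed number of different cores have pairwise disjoint subsets of size $k_0-O(g)$. By (3.2), the factorial moments satisfy, for fixed $j$,
$$
\mathbb E[(Y_1)_j\mid G']\le(1+o(1))(\theta^2N'_{k-2})^j,\qquad
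\mathbb E[(Y_2)_j\mid G']\le(CL\theta^2N'_{k-1})^j.\tag{3.9}
$$

Fix $\delta\in(0,1)$. Let $\mathcal R$ be the event that $G'$ is clustered and that $R_k(G')$ and $R_{k-1}(G')$ are at most $1+\delta$. By Lemmas 3.1 and 3.4, $\mathbb P(\mathcal R^c)$ is smaller than any fixed power of $1/d$. Since $\theta\lambda=\rho$, on $\mathcal R$ we have
$$
\frac{\theta^2N'_{k-2}}{K+N'_k}\le(1+\delta)^2c_k(G')+O(\rho^3),\qquad
\frac{L\theta^2N'_{k-1}}{K+N'_k}=O(L\rho^3).
$$
Also $y\le(Y_1+Y_2)/(K+N'_k)$ and $1/K=o(\rho^2)$. Thus (3.9) gives, on $\mathcal R$,
$$
\mathbb E[y^2\mid G']\le(1+\delta)^4c_k(G')^2+o(\rho^4),\qquad \mathbb E[y^j\mid G']=O(\rho^{2j}).
$$
When $G$ is clustered, $c_k(G')\le c$. Since $\delta$ is arbitrary, we conclude that
$$
\mathbb Ey^2\le\mathbb Ec^2+o(\rho^4),\qquad \mathbb Ey^j=O(\rho^{2j})\quad\text{for each fixed }j.\tag{3.10}
$$
Combining (3.8) and (3.10) yields $\mathbb E(y-c)^2=o(\rho^4)$.

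*Step 3: taking logarithms.* For clustered $G$ we have $Z=-\log(1-y)$, and so
$$
0\le Z-y\le yZ\le y^2(1+Z).
$$
Furthermore, $N_k(G)\le N_{k-1}(G-v)$ and $N_k(G+e)\ge N_k(G-v)$. It follows that
$$
Z\le\log\big(1+\lambda R_k(G-v)\big).
$$
Lemma 3.4 now gives $\|Z\|_8=O(L)$. By Hölder's inequality and (3.10),
$$
\|y^2(1+Z)\|_4\le\|y\|_{16}^2\,\|1+Z\|_8=O(L\rho^4).
$$
Thus $\|Z-y\|_4=o(\rho^2)$, and both assertions follow. ∎

## 4. Applications to the independence number

We now prove the three lemmas of Section 2. A Poisson variable with mean $t(1-2\eta/L)$ is at most $m_-$ with probability at least $1/2$. Lemma 3.1 therefore shows that, with probability at least $1-2e^{-\sqrt n}$, all the graphs $G_m$ with $m\ge m_-$ are clustered.

### 4.1. Tail probabilities

We use Rosenthal's inequality for martingale differences $(\chi_i)$; see Burkholder [7]:
$$
\mathbb E\Big(\sum_i\chi_i\Big)^4\le C\,\mathbb E\Big(\sum_i\mathbb E[\chi_i^2\mid\mathcal F_{i-1}]\Big)^2+C\sum_i\mathbb E\chi_i^4.
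$$

*Proof of Lemma 2.2.* Let $G=G(n,p)$ and $k\ge k_0+2$. Reveal the pairs one at a time. The martingale difference of $X_k(G)$ at the pair $e$ is $p-\mathbf 1\{e\in G\}$ times the conditional expectation of $X_k(G-e)-X_k(G+e)$ given the earlier pairs. This last difference does not depend on whether $e\in G$, and its fourth moment is $O(\rho^8)$ by Theorem 3.5. Hence
$$
\mathbb E(X_k-\mathbb EX_k)^4\le C(t^2+t)\rho^8\le C\sigma^4L^4.
$$
Comparing two independent copies of $X_k$ gives, for $j\ge1$,
$$
\mathbb P(X_k=0)\,\mathbb P(X_k>jL/4)\le C\sigma^4j^{-4}.\tag{4.1}
$$
For $j\ge7$, Lemmas 3.1 and 3.3(i) and Markov's inequality give
$$
\mathbb P(W\ge k+j,\ X_k\le jL/4)\le Kd^{j/4}\rho^j+e^{-\sqrt n}\le2^{-j}+e^{-\sqrt n}.\tag{4.2}
$$

Let $j$ be an integer with $7\le j\le\eta/p$. First take $k=k_*+1$. Then $\mathbb P(X_k=0)\ge1/2$, so (4.1) and (4.2) yield
$$
\mathbb P(W>k_*+j)\le C(1+\sigma)^4j^{-4}.
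$$
Next take $k=k_*-j$, which is at least $k_0+2$. By (4.2), $\mathbb P(X_k>jL/4)\ge1/4$. Hence (4.1) yields
$$
\mathbb P(W<k_*-j)\le\mathbb P(X_k=0)\le C\sigma^4j^{-4}.
$$
The remaining values of $x$ follow by rounding and enlarging $C$. ∎

### 4.2. The time spent at one level

We first estimate how long a given collection of clusters survives.

**Lemma 4.1.** *Fix $x>\delta>0$. Let $G$ be a clustered graph on $[n]$ and let $k>k_0$. Add independent uniform pairs to $G$, and let $T$ be the number added when the independence number is first below $k$. The following hold uniformly in $G$ and $k$.*

(i) *If $N_k(G)\ge d^x$, then $T\ge(x-\delta)D$ whp.*

(ii) *If $N_k(G)\le d^x$ and $\alpha(G)\le k+3$, then $\mathbb E(T-xD)_+=o(D)$.*

*Proof.* (i) Choose independent $k$-sets from $\lceil d^x\rceil$ different clusters. Let $U$ count those that contain none of the first $m=\lceil(x-\delta)D\rceil$ new pairs. A pair falls in a given set with probability $(1+o(1))\rho^2$, so $\mathbb EU\ge d^{\delta-o(1)}\to\infty$.

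A pair falls in two given sets with probability at most $(g/n)^2$, and
$$
D(g/n)^2=O(\eta/L).\tag{4.3}
$$
Consequently
$$
\mathbb EU^2\le\mathbb EU+e^{2m(g/n)^2}(\mathbb EU)^2=(1+o(1))(\mathbb EU)^2.
$$
Thus $U>0$ whp.

(ii) While a cluster has height at least $k$, each new pair lowers its height with conditional probability at least
$$
\beta=\binom{k_0-2g}{2}\Big/\binom n2\sim\rho^2.
$$
Four such events bring its height below $k$. Therefore
$$
\mathbb P(T>m)\le d^x\,\mathbb P(\mathrm{Bi}(m,\beta)\le3)
\le\exp\big(xL+3\log L-(1-1/L)\beta m\big).
$$
So $T$ is stochastically dominated by $(x+o(1))D$ plus an exponential variable with mean $O(\rho^{-2})=o(D)$. ∎

*Proof of Lemma 2.3.* For a family $\mathcal A$ of graphs, define
$$
\nu(\mathcal A)=\int_{|s-t|\le2\eta t/L}\mathbb P\big(G(n,p_s)\in\mathcal A\big)\,ds
=\sum_{m\ge0}w(m)\,\mathbb P(G_m\in\mathcal A).
$$
Here $w(m)$ is the integral of the gamma density $e^{-s}s^m/m!$ over the same range. We have $w(m)\le1$ for all $m$, and $w(m)\ge1/2$ for $m_-\le m\le m_+$ by Chebyshev's inequality. Thus
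$$
\frac12\sum_{m=m_-}^{m_+}\mathbb P(G_m\in\mathcal A)\le\nu(\mathcal A)\le\sum_{m\ge0}\mathbb P(G_m\in\mathcal A).\tag{4.4}
$$
The graphs that are not clustered have $\nu$-measure $o(1)$.

For $k>k_0$, let $S_k'$ be the number of times $m\ge0$ at which $\alpha(G_m)=k$ and $1\le N_k(G_m)\le d$. Apply Lemma 4.1(ii) at the first such time. This gives
$$
\mathbb E(S_k'-D)_+=o(D).\tag{4.5}
$$
By (4.4), (4.5) and Lemma 3.3(iii),
$$
\nu(\alpha=k)\le2D+CL^{-1}\nu(\alpha=k+1).
$$
Taking the maximum over $k>k_0$, we find that for all these $k$,
$$
\nu(\alpha=k)\le3D,\qquad \nu(\alpha=k,\ N_k>d)=O(D/L).\tag{4.6}
$$
It follows from (4.4) that $\mathbb E(S_k-S_k')_+=o(D)$. With (4.5), this proves the first assertion.

Now let $|k-\kappa|\le\eta/(2p)$. By (2.2), whp the process is clustered from time $m_-$ onwards, and it enters and leaves level $k$ between times $m_-$ and $m_+$. Put $x=d/L^3$. We claim that whp
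$$
N_k(G_{T_{k+1}})\ge(x-1)/2.\tag{4.7}
$$

Consider a clustered state with independence number $k+1$, and fix a maximum independent set $I$. The next pair can lower the independence number only if it lies in $I$. This has probability at most $2\rho^2$. By (4.4), (4.6) and Lemma 3.3(ii), the probability of entering level $k$ from such a state with $N_k\le x$ is at most
$$
4\rho^2\,\nu(\alpha=k+1,\ 1\le N_k\le x)\le36\rho^3xD=O(1/L).
$$

Suppose instead that $N_k>x$. For each cluster not containing $I$, the probability that the next pair both lies in $I$ and lowers that cluster is at most $(g/n)^2$. By Markov's inequality, the probability that the pair lies in $I$ and lowers at least half of the other $N_k-1$ clusters is at most $2(g/n)^2$. Summing over time gives at most $2(g/n)^2\,\mathbb ES_{k+1}$, which is $o(1)$ by (4.3). This proves (4.7).

Since $x=d^{1-o(1)}$, Lemma 4.1(i) at the stopping time $T_{k+1}$ shows that $S_k\ge(1-o_P(1))D$. Hence $\mathbb E(D-S_k)_+=o(D)$, which completes the proof. ∎

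### 4.3. Concentration of the hitting time

We use the inequality of Efron and Stein [12] in the following form. If $f$ is a symmetric function of independent identically distributed variables $e_1,\dots,e_m$, then for any function $f'$ of the first $m-1$ variables,
$$
\operatorname{Var}f\le m\,\mathbb E(f-f')^2.\tag{4.8}
$$

*Proof of Lemma 2.4.* Write $k=k_*$ and fix $\delta\in(0,1/4)$. For $m\ge m_-$, put
$$
\pi(m)=\mathbb P\big(G_{m_-}\text{ is clustered},\ N_k(G_m)\ge K\big).
$$
This is non-increasing, and $\pi(m_+)\to0$ by (2.2). Let $m_1$ be the first $m\ge m_-$ with $\pi(m)\le1-\delta$, and let $m_2$ be the first with $\pi(m)\le\delta$. We claim that
$$
m_2-m_1\le\delta B.\tag{4.9}
$$

Define
$$
v(m)=\mathbb E\big(X_k(G_m)-X_k(G_{m+1})-c_k(G_m)\big)^2.
$$
By Theorem 3.5, the average of $v$ under $\mathrm{Po}(s)$ is $o(\rho^4)$, uniformly for $s\in[m_-,m_+]$. This law gives mass at least $1/(C\sqrt t)$ to each integer in $[s,s+\sqrt t]$. Since $B\ge\sqrt t$, it follows that
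$$
\sum_{m\in\mathcal I}v(m)=o(B\rho^4)\tag{4.10}
$$
for every interval $\mathcal I\subset[m_-,m_+]$ of length at most $B$.

Suppose that (4.9) fails along a subsequence, and put $h=\lfloor\delta B/3\rfloor$. By (4.10), some $m'\in(m_1,m_1+h]$ has $v(m'-1)=o(\rho^4)$. Apply (4.8) with
$$
f=X_k(G_{m'}),\qquad f'=X_k(G_{m'-1})-c_k(G_{m'-1}).
$$
We obtain $\operatorname{Var}X_k(G_{m'})=o(t\rho^4)$. Since $m'\ge m_1$, the event $X_k(G_{m'})\le\log2$ has probability at least $\delta-o(1)$. Chebyshev's inequality and $B\rho^2\ge L$ now give
$$
\mathbb EX_k(G_{m'})\le\log2+o(\sqrt t\,\rho^2)=o(B\rho^2).
$$

On the other hand, for $m'\le m<m'+h$ we have $m<m_2$, and so $\mathbb Ec_k(G_m)\ge\delta\rho^2/2$. As $X_k\ge0$, telescoping and the Cauchy–Schwarz inequality give
$$
\mathbb EX_k(G_{m'})\ge\sum_{m=m'}^{m'+h-1}\Big(\mathbb Ec_k(G_m)-\sqrt{v(m)}\Big)
\ge\frac{\delta h\rho^2}{2}-o(B\rho^2),
$$
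where the last step uses (4.10). The two bounds are incompatible, which proves (4.9).

We next locate $T_k$. Let $\tau=\max(m_2,T_{k+4})$, a stopping time. With probability at least $1-\delta-o(1)$, the graph $G_\tau$ is clustered, has $N_k<d^3$, and has independence number at most $k+3$. Lemma 4.1(ii) shows that $T_k\le\tau+(3+\delta)D$ with probability at least $1-\delta-o(1)$. By Lemma 2.3,
$$
T_k-T_{k+4}=(4+o_P(1))D,
$$
so that inequality can hold with $\tau=T_{k+4}$ only with probability $o(1)$. Therefore
$$
\mathbb P\big(T_k\le m_2+(3+\delta)D\big)\ge1-\delta-o(1).\tag{4.11}
$$

If $m_1=m_-$, then (4.9) and (4.11) would give $T_k\le m_-+5B$ with probability at least $1-\delta-o(1)$. By (2.3), whp $m_-+5B\le M<m_+$. We would obtain $\mathbb P(W<k_*)>1/2$, contrary to the choice of $k_*$.

Thus $m_1>m_-$, and so $\pi(m_1-1)>1-\delta$. Lemma 4.1(i) at time $m_1-1$, together with (2.2), gives
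$$
\mathbb P\big(T_k\ge m_1-1+(3-\delta)D\big)\ge1-\delta-o(1).\tag{4.12}
$$
By (4.9), (4.11) and (4.12), $T_k$ lies in a deterministic interval of length at most $3\delta B+1$ with probability at least $1-2\delta-o(1)$. This interval contains every median of $T_k$. Since $\delta$ can be arbitrarily small, the lemma follows. ∎
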